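\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\bar{\mathcal{A}}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sC}{\mathsf{C}}
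\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\se}{\mathsf{s}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdet}{sdet}

\begin{document}

\title[Elliptic Invariants of Calabi-Yau Zero Loci]{Mirror Theorem for Elliptic Invariants of Calabi-Yau Zero Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closed formula for the elliptic Gromov-Witten invariants of Calabi-Yau manifolds cut out of a Fano manifold by an ample vector bundle or by nef line bundles. The bundle need not split, and neither a torus action nor a GIT presentation is required. For complete intersections in projective space the formula is the mirror theorem of Kim and Lho for elliptic quasimap invariants. The proof combines a wall-crossing formula along rational tails with the genus one Virasoro constraints of the ambient manifold.
\end{abstract}

\maketitle

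\section{Introduction}

Let $Y$ be a connected smooth complex projective variety of dimension $m$, and let $E$ be a nef vector bundle of rank $r\ge 1$ on $Y$ with
\[ c_1(E)=c_1(Y). \]
Let $s$ be a section of $E$ transverse to the zero section. Its zero locus $X$ is smooth of dimension $d:=m-r$, and $c_1(X)=0$. Put
\[ \lan\;\ran^\infty_{1,0}:=\sum_{\beta\ne0}q^\beta\deg[\Mb_{1,0}(X,\beta)]^{\vir}, \]
where curve classes on subvarieties of $Y$ are recorded by their images in $H_2(Y,\mathbb Z)$.

For complete intersections in $\PP^m$, Kim and Lho \cite[Theorem 1.1]{KL} expressed the quasimap counterpart $\lan\;\ran^{0+}_{1,0}$ of this series through the Birkhoff factorization of the $I$-function. Our aim is to find such a formula for general $(Y,E)$.

Since $Y$ need not have a quasimap theory, we use a substitute. Let $\pi$, $f$ and $\omega$ denote the universal curve, the universal map and the relative dualizing sheaf over a space of stable maps. On $\Mb_{1,0}(Y,\beta)$ the sheaf $\EE=\pi_*\omega$ is a line bundle, and multiplication by $f^*s$ gives a section of
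\[ R\pi_*(f^*E\ot\omega)\ot\EE^\vee . \]
Its zero locus $Q(\beta)$ consists of the maps which send the \emph{core}, the minimal subcurve of genus one, into $X$. The rational tails are unconstrained and take the place of base points. In \S\ref{secW} we show that $Q(\beta)$ has a virtual class of dimension zero. Let
\[ \lan\;\ran^E_{1,0}:=\sum_{\beta\ne0}q^\beta\deg[Q(\beta)]^{\vir}. \]

We call $\beta$ \emph{positive} if there is no map $f:C\to Y$ of class $\beta$, with $C$ connected and nodal of genus one, such that $f^*E$ has a quotient line bundle of degree zero. If $E$ is ample, every $\beta\ne0$ is positive.

For a $K$-class $\cW$ of rank $\rho$, write $e_\lambda(\cW)=\sum_ic_i(\cW)\lambda^{\rho-i}$. In genus zero, $\cV:=\pi_*(f^*E\ot\omega(x_1))$ is a vector bundle. Define the \emph{$I$-operator} on $H^*(Y)=H^*(Y,\mathbb C)$ by
\begin{equation}\label{Iop}
\II(a):=a+\sum_{\beta\ne0}q^\beta\, ev_{1*}\left(\frac{e_z(\cV)\,ev_2^*a}{z-\psi_1}\cap[\Mb_{0,2}(Y,\beta)]^{\vir}\right).
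\end{equation}
By \cite{CG} it is determined by the genus zero invariants of $Y$ and the Chern classes of $E$. The $I$-function is
\[ I:=\II(1)=I_0+I_1/z+O(1/z^2), \]
where $I_0$ is a scalar series and $I_1$ takes values in $H^2(Y)$.

There is a unique Birkhoff factorization $\II=\II_-\II_+$ in which $\II_-=1+O(1/z)$ and the $q$-coefficients of $\II_+$ are polynomial in $z$. The operator $\sC:=\II_+|_{z=0}$ preserves the Hodge decomposition. Put
\[ \gamma_p:=\sdet\big(\sC|_{H^{p,\bullet}(Y)}\big)=\prod_{j}\det\big(\sC|_{H^{p,j}(Y)}\big)^{(-1)^{p+j}} \]
and
\begin{equation}\label{F}
\sF(Y,E):=\sum_{p=0}^m\frac{r^2+d-3(2p-m)^2}{48\,r}\,\log\gamma_p .
\end{equation}

\begin{Thm}\label{Main}
Suppose that $Y$ satisfies the Virasoro constraints in genus one. For every positive class $\beta$, the series $\lan\;\ran^E_{1,0}$ and $\sF(Y,E)$ have the same $q^\beta$-coefficient. In particular, if $E$ is ample, then
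\[ \lan\;\ran^E_{1,0}=\sF(Y,E). \]
\end{Thm}

The constraints are stated in \S\ref{secV}. The main theorem of the recent preprint \cite{Vir} says that they hold, in all genera, for every smooth projective variety. \emph{With that theorem, the Virasoro hypothesis can be dropped here and in Theorem \ref{GW}.} We keep it in the statements to show where \cite{Vir} enters. Independently of \cite{Vir}, the hypothesis holds when the quantum cohomology is generically semisimple \cite{DZ}. This is the case for Grassmannians and, by \cite{LLYZ}, for every $G/P$.

The second result is a wall-crossing formula. It does not use the Virasoro constraints.

\begin{Thm}\label{Wall}
\begin{multline*}
\lan\;\ran^\infty_{1,0}\big|_{q^\beta\mapsto q^\beta\exp(\int_\beta I_1/I_0)}-\lan\;\ran^E_{1,0}\\
=\frac{\chi_{\rm top}(X)}{24}\log I_0+\frac1{24}\int_X\frac{I_1}{I_0}\,c_{d-1}(TX).
\end{multline*}
\end{Thm}

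The quasimap series satisfies the same identity \cite{CKw,Zhou}. Hence $\lan\;\ran^E_{1,0}=\lan\;\ran^{0+}_{1,0}$ whenever $X$ has a quasimap theory with $I$-function $I|_X$. In this way Theorem \ref{Main} contains \cite[Theorem 1.1]{KL}; see \S\ref{secEx}.

Suppose now that $E=\bigoplus_aE_a$, where each $E_a$ is an ample bundle or a nef line bundle, and that every subcollection of the components $s_a$ of $s$ is transverse to the zero section. For a class $\beta$, let $Y_\beta$ be the common zero locus of the $s_a$ with $\int_\beta c_1(E_a)=0$. Let $E_\beta$ be the sum of the other $E_a$, restricted to $Y_\beta$. Only finitely many pairs $(Y_\beta,E_\beta)$ occur. If $Y_\beta$ is disconnected, we sum \eqref{F} over its components.

\begin{Thm}\label{GW}
Let $Y$ be Fano and $E=\bigoplus_aE_a$ as above, and suppose that the $Y_\beta$ satisfy the Virasoro constraints in genus one. Then
\begin{multline*}
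\lan\;\ran^\infty_{1,0}\big|_{q^\beta\mapsto q^\beta\exp(\int_\beta I_1/I_0)}
=\frac{\chi_{\rm top}(X)}{24}\log I_0+\frac1{24}\int_X\frac{I_1}{I_0}\,c_{d-1}(TX)\\
+\sum_{\beta\ne0}q^\beta\,\mathrm{Coeff}_{q^\beta}\,\sF(Y_\beta,E_\beta).
\end{multline*}
If $E$ is ample, the last sum is $\sF(Y,E)$.
\end{Thm}

For threefolds cut out by an ample, globally generated bundle of rank at least two, Corollary \ref{BCOV} puts this in the form predicted in \cite{BCOV}, with explicit discriminants and exponents. For other nef bundles Theorem \ref{Main} gives only the positive classes. The identity it asserts can fail in the remaining classes (Remark \ref{sharp}).

For complete intersections in projective space, Theorem \ref{GW} is due to Zinger \cite{Zinger} and Popa \cite{Popa}. Kim and Lho \cite{KL} also obtained a localized expression for toric and flag varieties, which they evaluated for projective space. Lho \cite{Lho} applied their method to hypersurfaces in a product of two projective spaces, and Hu \cite{Hu} and Lho and Oh \cite{LO} treated local geometries. All of these works rest on torus localization. Guo, Zhang and Zhou \cite{GZZ} go in the direction opposite to ours, from wall-crossing to the genus one Virasoro constraints of Fano complete intersections.

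The proof has three steps. In \S\ref{secW} we release the rational tails from $X$ one degree at a time, which proves Theorem \ref{Wall}. In \S\ref{secT} we exponentiate the Virasoro operators of $Y$ to the shift operator of the total space of $E^\vee$. The resulting constraint contains one unknown two-point invariant of genus one, and we show that it vanishes in positive classes. In \S\ref{secC} we evaluate the remaining terms by linear algebra.

The twist by $\omega$ goes back to the $p$-fields of Chang and Li \cite{CL}, and the induction on the degree of a tail is modelled on \cite{CKw,Zhou}. For shift operators see \cite{Ir,IK}. A relation between their logarithms and Virasoro operators is used for a different purpose in \cite{OAI}.

\section{Wall-Crossing along Rational Tails}\label{secW}

Here the genus $g\ge1$ is arbitrary, and the Calabi-Yau condition enters only at the very end. We use rational Chow groups of Artin stacks \cite{Kr} and virtual pull-backs \cite{Ma}. Moduli spaces and fiber products carry their derived structures, which supply compatible obstruction theories \cite{STV}. For a perfect complex $K$ of amplitude $[0,1]$ we write $\VV(K)$ for its total space. Locally this is the derived kernel of a map of vector bundles, so it is quasi-smooth over the base.

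\subsection{Zero loci with free tails}

A \emph{tail} of a pointed prestable curve $C$ is a connected genus zero subcurve $T$ which meets $C_0:=\overline{C\setminus T}$ in a single node $y$. It is \emph{free} if it carries no marking.

Let $\fB$ be the stack of $n$-pointed prestable curves of genus $g$ with a rank $r$ bundle $\cE$ and a nef line bundle $\mathcal L$, such that $\omega_C(\sum x_i)\ot\mathcal L^3$ is ample and $\cE$ is globally generated on every tail. It is smooth. Since the curves are polarized, its open substacks of finite type are quotient stacks. The bundle $E$ and a fixed ample line bundle on $Y$ define a map $\Mb_{g,n}(Y,\beta)\to\fB$. The \emph{degree} of a tail is its $\mathcal L$-degree.

Consider a branch of the boundary of $\fB$ on which a tail $T$ is chosen. Let $L_0,L_T$ be the cotangent lines of $C_0,T$ at $y$, with first Chern classes $\psi_0,\psi_T$. The normal bundle of the branch is $N=L_0^\vee\ot L_T^\vee$. The tail sweeps out a divisor $\cT$ in the universal curve, and
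\begin{equation}\label{restr}
\cO(\cT)|_{C_0}=\cO(y),\qquad\cO(\cT)|_T=\cO(-y)\ot N,\qquad\cO(\cT)|_y=L_0^\vee .
\end{equation}

Let $\nu:\fD_k\to\fB$ be the stack of objects with a chosen free tail of degree $k$. It is the normalization of a normal crossings divisor. By stability, distinct free tails of degree $k$ are disjoint. Let $\cT_k$ be the divisor they sweep out, and put
\[ \cE_k:=\cE(\cT_1+\dots+\cT_k). \]
If $T$ is maximal among the free tails of degree at most $k$, a comparison of multidegrees and of fibers at $y$ gives
\begin{equation}\label{Ek}
\cE_k|_T\cong\cE|_T\ot\omega_T(y)\ot L_0^\vee .
\end{equation}
This bundle has no $H^1$, because $H^0(T,\cE^\vee(-y))=0$.

For $a\le b$ let $K_{a,b}$ be the fiber of $R\pi_*\cE_a\to R\pi_*\cE_b$. On each curve, the cokernel of $\cE\to\cE_b$ is a sum of bundles \eqref{Ek}. Hence $H^1(\cE_a)\to H^1(\cE_b)$ is surjective, and $K_{a,b}$ has amplitude $[0,1]$.

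Since $s$ is transverse, the map $(E,s):Y\to[\mathbb A^r/GL_r]$ is smooth. Therefore $\Mb_{g,n}(Y,\beta)\to\VV(R\pi_*\cE)$ is quasi-smooth. Define
\[ M^k_{g,n}(\beta):=\Mb_{g,n}(Y,\beta)\times_{\VV(R\pi_*\cE)}\VV(K_{0,k}). \]
This is the derived zero locus of the image of $f^*s$ in $R\pi_*\cE_k$. It is proper and quasi-smooth, so it has a virtual class, whose dimension does not depend on $k$. Clearly $M^0_{g,n}(\beta)=\Mb_{g,n}(X,\beta)$.

For $(g,n)=(1,0)$ the canonical section of $\omega\ot\pi^*\EE^\vee$ vanishes exactly on the tails. It vanishes to first order, as one sees by restricting it to the core. Its divisor is thus $\sum_k\cT_k$, and
\[ M^k_{1,0}(\beta)=Q(\beta)\quad\text{for }k\gg0 . \]

\subsection{A normal crossings lemma}

Let $\nu:\fD\to\fB$ be the normalization of a normal crossings divisor, with normal bundle $N$. Let $F$ be a vector bundle on $\fD$, of rank $\rho$ on a given component, and put
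\[ K:=\nu_*(F\ot N)[-1],\quad U:=\VV(K),\quad\theta:=\sum_{i\ge0}c_{\rho-1-i}(F)\,c_1(N)^i. \]
Let $\fD^{(j)}$ parametrize points of $\fB$ with $j$ ordered distinct branches. We use the subscript $i$ for objects pulled back from the $i$-th branch. That branch contributes to $K|_{\fD^{(j)}}$ a summand with cohomology sheaves $F_i$ and $F_i\ot N_i$. So the total space $U^{(j)}$ of $F_1\oplus\dots\oplus F_j$ has a finite map $\iota_j$ to $U$.

\begin{Lem}\label{nc}
$\displaystyle[U]^{\vir}=\sum_{j\ge0}\frac1{j!}\,\iota_{j*}\big(\theta_1\cdots\theta_j\cap[U^{(j)}]\big)$.
\end{Lem}

\begin{proof}
Components with $\rho=0$ can be discarded. Locally on $\fB$ the branches have equations $\zeta_i=0$, and $U$ is the derived zero locus of the vectors $\zeta_i\sigma_i$, where $\sigma_i\in\mathbb A^{\rho_i}$.

The ideals $(\zeta\sigma)$ and $(\sigma)$ on $\mathbb A^{1+\rho}$ have isomorphic Rees algebras. Hence the normal cone of $\{\zeta\sigma=0\}$ is $\{\zeta\sigma=0,\ \sigma\wedge\eta=0\}$, with $\eta\in\mathbb A^\rho$. Its cycle is
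\[ [\sigma=0]+[\zeta=0,\ \sigma\wedge\eta=0]. \]
The normal cone of a product is the product of the normal cones. It follows that the cycle of the intrinsic normal cone of $U/\fB$ in $h^1/h^0(K)$ is $\sum_j\frac1{j!}\iota_{j*}[\mathfrak C_j]$. Here $\mathfrak C_j$ is the preimage of the locus $\{\sigma_i\wedge\eta_i=0,\ i\le j\}$ under the smooth surjection
\[ \iota_j^*\,h^1/h^0(K)\longrightarrow\bigoplus_{i\le j}F_i\ot N_i . \]
The condition $\sigma_i\wedge\eta_i=0$ says that $\cO\oplus N_i^\vee\to F_i$ has rank at most one. By the Thom-Porteous formula its class is $c_{\rho_i-1}(F_i-N_i^\vee)=\theta_i$. So $[\mathfrak C_j]$ is the flat pull-back of $\theta_1\cdots\theta_j\cap[U^{(j)}]$. Now intersect with the zero section.
\end{proof}

\subsection{The proof of Theorem \ref{Wall}}

By \eqref{Ek} and the sequence $0\to\cE_{k-1}\to\cE_k\to\cE_k|_{\cT_k}\to0$,
\[ K_{k-1,k}=\nu_*(F\ot N)[-1],\qquad F:=H^0(T,\cE_{k-1}(-y))=\cV\ot L_T, \]
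where $\cV=H^0(T,\cE\ot\omega_T(y))$ on $\fD_k$. Write $[\;\cdot\;]_+$ for the part with nonnegative powers of $z$. For this $F$,
\[ \theta=\frac{e_{z}(\cV)-e_{\psi_T}(\cV)}{z-\psi_T}\Big|_{z=-\psi_0}=\Big[\frac{e_z(\cV)}{z-\psi_T}\Big]_+\Big|_{z=-\psi_0}. \]

The triangle $K_{0,k-1}\to K_{0,k}\to K_{k-1,k}$ shows that the map $M^k_{g,n}(\beta)\to U=\VV(K_{k-1,k})$ is quasi-smooth. We pull back Lemma \ref{nc} along it. Over $\fD_k^{(j)}$ the map $\bigoplus F_i\to R\pi_*\cE_{k-1}$ is extension by zero. Its cone is $R\Gamma(C_0,\cE_{k-1})$, where $C_0$ is the closure of the complement of the $j$ chosen tails. Hence $M^k_{g,n}(\beta)\times_UU^{(j)}$ is the disjoint union of the spaces
\[ M^{k-1}_{g,n+j}(\beta_0)\times_{Y^j}\prod_{i=1}^j\Mb_{0,1}(Y,\beta_i), \]
where $\sum\beta_i=\beta$ and $\beta_1,\dots,\beta_j$ have degree $k$.

Let $\mathcal F^k(\mathbf t)$, for $\mathbf t\in H^*(Y)[z]$, be the genus $g$ descendant potential of the spaces $M^k$. We have shown that
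\[ \mathcal F^k(\mathbf t(z))=\mathcal F^{k-1}(\mathbf t(z)+\mathbf m_k(-z)), \]
where
\[ \mathbf m_k(z):=\sum_{\deg\beta=k}q^\beta\, ev_{1*}\Big(\Big[\frac{e_z(\cV)}{z-\psi_1}\Big]_+\cap[\Mb_{0,1}(Y,\beta)]^{\vir}\Big). \]
The string equation gives $\sum_k\mathbf m_k=[zI-z]_+=(I_0-1)z+I_1$. Therefore $\lan\;\ran^E_{1,0}$ is the genus one descendant potential of $X$ at $(1-I_0)z+I_1$.

By the dilaton and divisor equations, the maps to $X$ of nonzero class contribute $\lan\;\ran^\infty_{1,0}$ after the stated substitution. The constant maps contribute
\[ -\frac{\chi_{\rm top}(X)}{24}\log I_0-\frac1{24}\int_X\frac{I_1}{I_0}\,c_{d-1}(TX). \]
This proves Theorem \ref{Wall}. \qed

\section{Twisted Elliptic Expression}\label{secT}

\subsection{Genus zero theory}

We twist the Gromov-Witten theory of $Y$ by
\[ \Theta_\lambda:=e_\lambda\big(R\pi_*(f^*E\ot\omega)\big). \]
By Serre duality this is the multiplicative class of $R\pi_*f^*E^\vee$ attached to the series $1/(\lambda-x)$. Put $e_\lambda:=e_\lambda(E)$. The twisted pairing is $(a,b)=\int_Yab/e_\lambda$, and $\{\phi_i\},\{\phi^i\}$ denote dual bases for it. Koszul signs are understood. We work in
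\[ \cH:=H^*(Y)[z,z^{-1}]((\lambda^{-1}))[[q]], \]
and $\cH_+$ is the part without negative powers of $z$.

We write $\lan\cdots\ran^{\rm des}_g$ and $\lan\cdots\ran_g$ for the twisted descendant and ancestor correlators, summed over $\beta$ with weight $q^\beta$. The insertions lie in $\cH_+$. In an ancestor correlator, $z$ stands for the psi-class pulled back from $\Mb_{g,n}$.

Let $*$ be the twisted small quantum product, and let $S(\lambda,z)$ be the twisted $S$-operator at the origin. Since $\Theta_\lambda\, ev_1^*e_\lambda=e_\lambda(\cV)$, we have
\begin{equation}\label{S}
S(\lambda,z)^{-1}a=a+\sum_{\beta\ne0}q^\beta ev_{1*}\Big(\frac{e_\lambda(\cV)\,ev_2^*a}{-z-\psi_1}\cap[\Mb_{0,2}(Y,\beta)]^{\vir}\Big).
\end{equation}
In particular $\II=S(z,-z)^{-1}$. For the same reason $*$ and $S^{\pm1}$ are polynomial in $\lambda$. Here and below, polynomiality refers to each $q$-coefficient.

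Give $H^{p,j}(Y)$ degree $p$, and put $\deg z=\deg\lambda=1$ and $\deg q=0$. Since $c_1(E)=c_1(Y)$ and virtual classes are algebraic, $*$ and $S$ have degree zero and respect the grading by $p-j$.

Fix a divisor class $H$ on $Y$. Put $A:=H*$ and $\partial q^\beta:=(\int_\beta H)q^\beta$. With $\dagger$ the adjoint for the untwisted pairing, unitarity and the quantum differential equation read
\begin{equation}\label{QDE}
e_\lambda^{-1}S(\lambda,z)\,e_\lambda=(S(\lambda,-z)^{-1})^\dagger,\qquad z\,\partial S=AS-SH .
\end{equation}

\subsection{The Virasoro constraints}\label{secV}

Following \cite{Gq}, the quantization of an infinitesimal symplectic operator $\cA$ is
\begin{equation}\label{quant}
\hat\cA=\frac{\mathrm{Res}_z(\mathbf q(-z),\cA\mathbf q(z))}{2\hbar}+\partial_{[\cA\mathbf q]_+}
+\frac\hbar2\sum_{k,i}\partial_{\phi_iz^k}\,\partial_{[\cA\phi^i(-z)^{-k-1}]_+},
\end{equation}
where $\mathbf q=\mathbf t-z$ and the pairing is that of the theory in question. We call $\cA$ a \emph{constraint} of a theory with total potential $\mathcal D$ if the coefficients of $\hbar^{-1}$ and $\hbar^0$ in $\mathcal D^{-1}\hat\cA\mathcal D$ are independent of $\mathbf t$.

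Let $\mu$ act on $H^{p,j}(Y)$ by $p-m/2$, and put
\[ l_0:=z\partial_z+\tfrac12+\mu+c_1(Y)/z,\qquad l_k:=z^{-1}(zl_0)^{k+1}\quad(k\ge-1). \]
The hypothesis of Theorem \ref{Main} is that every $l_k$ is a constraint of the untwisted descendant theory of $Y$. The condition at order $\hbar^{-1}$ always holds \cite{LT}.

Define the shift matrix
\[ \sM(\lambda,z):=S(\lambda,z)\,e_\lambda\,S(\lambda-z,z)^{-1}. \]
Put $\epsilon:=z/\lambda$ and
\[ \varphi:=\exp\Big(r+r\Big(\frac1\epsilon-\frac12\Big)\log(1-\epsilon)\Big)=1-\frac r{12}\epsilon^2+O(\epsilon^3). \]

\begin{Prop}\label{constraint}
The twisted ancestor theory has a constraint $\bA$, linear over $\mathbb C((\lambda^{-1}))[[q]]$, which acts on homogeneous $a\in\cH$ by
\begin{equation}\label{Abar}
\bA a=z^{-1}\varphi\,(1-\epsilon)^{-\kappa}\,\sM(\lambda,z)\,a(\lambda-z,z),\qquad\kappa:=\deg a+\frac{1-m}2 .
\end{equation}
\end{Prop}

\begin{proof}
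On elements of the degree of $a$, the operator $zl_0/\lambda$ equals $(\kappa z+c_1(Y))/\lambda-z\partial_\lambda$. It preserves the degree, so
\begin{equation}\label{expl}
\exp(zl_0/\lambda)\,a=(1-\epsilon)^{-\kappa-c_1(Y)/z}\,a(\lambda-z,z).
\end{equation}
The operator $z^{-1}\exp(zl_0/\lambda)=\sum_{k\ge-1}l_k/((k+1)!\,\lambda^{k+1})$ is a constraint of the untwisted theory.

Let $w$ run over the Chern roots of $E$, and define the multiplication operator $\Gamma(\lambda)$, of degree zero, by
\begin{multline*}
\log\Gamma=\sum_w\Big(\frac{(\lambda+w)\log(1+w/\lambda)-w}z+\frac12\log\Big(1+\frac w\lambda\Big)\\
+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac z{\lambda+w}\Big)^{2k-1}\Big).
\end{multline*}
By quantum Riemann-Roch \cite{CG}, the quantization of $\Gamma$ takes the untwisted descendant potential to the twisted one. This holds up to a constant factor and a rescaling of $q$, $\hbar$ and the pairing by powers of $\lambda$. By \cite{KM} and \cite[Appendix 2]{CG}, the quantization of $S$ takes the twisted descendant potential to the ancestor potential, again up to a constant factor.

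Quantization respects conjugation up to constants. Moreover, the part of genus at most one of a transformed potential depends only on the same part of the original one. Hence
\[ \bA:=\lambda^r\,S\,\Gamma\,z^{-1}\exp(zl_0/\lambda)\,\Gamma^{-1}S^{-1} \]
is a constraint of the ancestor theory. The functional equation of the Stirling series gives
\[ \Gamma(\lambda)/\Gamma(\lambda-z)=\lambda^{-r}e_\lambda\,\varphi\,(1-\epsilon)^{c_1(E)/z}. \]
Together with \eqref{expl} and $c_1(E)=c_1(Y)$, this proves \eqref{Abar}.
\end{proof}

The vector field $\bA$ is tangent to the ancestor Lagrangian cone. Near $-z$ this cone contains $z\cH_+$, with tangent space $\cH_+$. Therefore
\begin{equation}\label{tangent}
\bA(z\cH_+)\subset\cH_+ .
\end{equation}
Put $u:=\bA z$, and let $[\;\cdot\;]_k$ denote the coefficient of $z^k$. Genus zero ancestor correlators have at least three insertions. So the lowest terms of the constraint, computed from \eqref{quant}, are
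\begin{align}
[u]_0*a&=[\bA a]_{-1},\label{V0}\\
\lan u,v,a,b\ran_0&=\lan[\bA v]_+,a,b\ran_0+\lan v,[\bA a]_+,b\ran_0+\lan v,a,[\bA b]_+\ran_0,\label{V1}\\
\lan u,v\ran_1&=\lan[\bA v]_+\ran_1-\tfrac12\str\big(a\mapsto[v]_0*[\bA(a/z)]_0\big),\label{V2}
\end{align}
for $a,b\in H^*(Y)$ and even $v\in\cH_+$.

\subsection{Birkhoff factorization}

Put $G:=e_\lambda^{-1}\sM$ and $\se:=I_0\,e_\lambda$.

\begin{Prop}\label{Birk}
The operators $G^{\pm1}$ are polynomial in $\lambda$ and $z$, of degree zero. Moreover
\[ G(0,0)=\sC,\qquad\gamma_p=\gamma_{m-p},\qquad\sM1=\se,\qquad\sM(\lambda,0)=\se*{}. \]
\end{Prop}

\begin{proof}
By \eqref{QDE},
\begin{equation}\label{G}
G(\lambda,z)=(S(\lambda,-z)^{-1})^\dagger\,S(\lambda-z,z)^{-1}.
\end{equation}
So $G=1+O(q)$ has degree zero and is polynomial in $\lambda$ and $z^{\pm1}$. By \eqref{Abar} and \eqref{tangent} it has no negative powers of $z$.

At $\lambda=0$ the last factor of \eqref{G} is $\II(-z)$ and the first is $1+O(1/z)$. Hence $G(0,z)=\II_+(-z)$. Formula \eqref{G} also gives $G(\lambda,z)^\dagger=G(\lambda-z,-z)$. Thus $\sC^\dagger=\sC$, and $\gamma_p=\gamma_{m-p}$.

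For degree reasons $G1$ is a scalar, so $G1=\II_+1=I_0$. The last assertion is \eqref{V0}.
\end{proof}

\subsection{Genus one theory}

From now on let
\[ v:=\sM(\lambda+z,z)^{-1}H . \]
By Proposition \ref{Birk}, $v$ lies in $\cH_+$, has degree $1-r$, and satisfies $\se*[v]_0=H$.

\begin{Lem}\label{H1}
Let $f:C\to Y$ be a map of positive class from a connected nodal curve of genus one. Let $\cP$ be a line bundle on $C$. Assume that $\cP$ has degree zero on every component, or that it has degrees $1$ and $-1$ on two components of the core and degree zero elsewhere. Then $H^1(C,f^*E\ot\omega_C\ot\cP)=0$.
\end{Lem}

\begin{proof}
By Serre duality we must show that every $\alpha:f^*E\to\cP^{-1}$ is zero. Since $E$ is nef, $\alpha$ vanishes on a component as soon as its number of zeros there exceeds the degree of $\cP^{-1}$.

In the first case $\alpha$ is therefore zero or surjective, and positivity excludes the latter. In the second case the core is a cycle of rational curves, and $\alpha$ vanishes on the component where $\cP^{-1}$ has degree $-1$. The vanishing spreads in both directions to two nodes of the component of degree $1$, and then to all of $C$.
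\end{proof}

\begin{Prop}\label{vanish}
The $q^\beta$-coefficient of $\lan\se,v\ran_1$ is zero for every positive class $\beta$.
\end{Prop}

\begin{proof}
Take $(g,n)=(1,2)$. For $j=1,2$, a \emph{$j$-tail} is a tail whose only marking is $x_j$. The $j$-tails of a curve are nested and have distinct degrees. So the curves with a $j$-tail of degree $k$ form a smooth divisor in $\fB$. Let $\cT_{j,k}$ be the divisor swept out by these tails, and put
\[ \cP:=\cO\Big(x_1+\sum_k\cT_{1,k}\Big)\ot\cO\Big(x_2+\sum_k\cT_{2,k}\Big)^{-1}. \]
We claim that
\begin{equation}\label{light}
\lan\se,v\ran_1=\sum_\beta q^\beta\int_{[\Mb_{1,2}(Y,\beta)]^{\vir}}ev_2^*H\cdot e_\lambda\big(R\pi_*(f^*E\ot\omega\ot\cP)\big).
\end{equation}

Let $i$ be the inclusion of one of these smooth divisors, with tail $T$ and $\delta:=c_1(N)=-\psi_0-\psi_T$. For a bundle $\cG$ on the universal curve put $\cW:=R\Gamma(T,\cG(-y))$. By \eqref{restr},
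\[ R\pi_*\cG(\cT)-R\pi_*\cG=i_*(\cW\ot N),\qquad i^*R\pi_*\cG=R\Gamma(C_0,\cG)+\cW . \]
Riemann-Roch without denominators \cite[\S15.3]{Fu} on $\fB$ then gives
\begin{multline}\label{RR}
e_\lambda(R\pi_*\cG(\cT))-e_\lambda(R\pi_*\cG)\\
=i_*\Big(e_\lambda(R\Gamma(C_0,\cG))\,\frac{e_{\lambda+\delta}(\cW)-e_\lambda(\cW)}\delta\Big).
\end{multline}

With $\cO(x_1-x_2)$ in place of $\cP$, the right side of \eqref{light} is $\lan e_\lambda,H/e_{\lambda+z}\ran_1^{\rm des}$. We add the divisors $\cT_{j,k}$ in order of increasing $k$, one marking at a time, and write $z$ for $\psi_0$. The tails of the other marking are the same on $C$ and on $C_0$, so the two markings do not interact.

When $\cT_{1,k}$ is added, apply \eqref{RR} with $\cG$ the old bundle. On $C_0$ it is $f^*E\ot\omega_{C_0}(y)$, apart from the twist at the other marking. As in \eqref{Ek}, $\cW\ot N=\cV\ot L_0^\vee$. So the correction is a correlator of $C_0$ whose insertion at $y$ is the push-forward from the tail of
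\[ e_\lambda\,\Big[\frac{e_{\lambda-z}(\cV)}{-z-\psi_T}\Big]_+ . \]

When $\cT_{2,k}$ is subtracted, apply \eqref{RR} with $\cG$ the new bundle. On $C_0$ it is $f^*E\ot\omega_{C_0}$, apart from the twist at the other marking, and $\cW=R\Gamma(T,f^*E\ot\omega_T)\ot L_0$. The insertion at $y$ is now the push-forward of
\[ \Big[\frac1{e_{\lambda+z}}\cdot\frac{e_{\lambda+z}(\cV)\,ev_2^*H}{-z-\psi_T}\Big]_+ . \]

Sum over $k$ and use \eqref{S}. The right side of \eqref{light} becomes
\begin{multline*}
\big\lan[e_\lambda S(\lambda-z,z)^{-1}1]_+,\ [e_{\lambda+z}^{-1}S(\lambda+z,z)^{-1}H]_+\big\ran_1^{\rm des}\\
=\big\lan[S^{-1}\se]_+,[S^{-1}v]_+\big\ran_1^{\rm des}.
\end{multline*}
This equals $\lan\se,v\ran_1$ by \cite{KM}, which proves the claim.

The bundle $\cO(x_j+\sum_k\cT_{j,k})$ has degree one on a single component and degree zero on the others. That component carries the maximal $j$-tail, or $x_j$ itself if there is no $j$-tail. If it lies outside the core, it is the root of the smallest tail containing both markings, so it is the same for $j=1$ and $j=2$. Thus Lemma \ref{H1} applies to $\cP$.

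For positive $\beta$ it follows that $R\pi_*(f^*E\ot\omega\ot\cP)$ is a vector bundle of rank $\int_\beta c_1(Y)$. The virtual dimension is $\int_\beta c_1(Y)+2$, so the integral in \eqref{light} vanishes.
\end{proof}

\section{Explicit Computations}\label{secC}

We now evaluate \eqref{V2}. Write it as $\mathbf{Vert}+\mathbf{Loop}=0$, where $\mathbf{Vert}:=\lan[\bA v]_+\ran_1-\lan u,v\ran_1$ and $\mathbf{Loop}$ is the supertrace term.

\subsection{Trace identities}

Write
\[ \sM=\sM(\lambda,0)\,(1+g_1z+g_2z^2+\cdots),\qquad\Lambda_k:=\sum_p\Big(p-\frac m2\Big)^k\partial\log\gamma_p . \]
By Proposition \ref{Birk}, $g_k$ is polynomial in $\lambda$ of degree $-k$, and $\Lambda_1=0$. A supertrace which is polynomial in $\lambda$ and homogeneous of degree $k$ is a $q$-series times $\lambda^k$, and it vanishes if $k<0$. In particular $\str(Ag_2)=0$.

By \eqref{QDE}, $z\,\partial\sM=A(\lambda)\sM-\sM A(\lambda-z)$. Since $A$ commutes with $\sM(\lambda,0)$, the coefficient of $z$ gives
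\[ G(\lambda,0)^{-1}\partial G(\lambda,0)=[A,g_1]+\partial_\lambda A . \]
Multiply by $\mu^k$ and take the supertrace. Each term has degree zero, so it can be evaluated at $\lambda=0$, where $A\mu=(\mu-1)A$. For $k=0,1,2$ we obtain
\begin{equation}\label{traces}
\begin{aligned}
\Lambda_0&=\lambda^{-1}\str A,\\
0&=\str(Ag_1)+\lambda^{-1}\str(\mu A),\\
\Lambda_2&=\str((2\mu-1)Ag_1)+\lambda^{-1}\str(\mu^2A).
\end{aligned}
\end{equation}

Put $c:=(m-3)/2$. Formula \eqref{Abar} and $\se*[v]_0=H$ give, for $a\in H^*(Y)$,
\begin{gather}
u=\varphi\,(1-\epsilon)^c\,\se,\qquad\bA v=z^{-1}\varphi\,(1-\epsilon)^{c+r}H,\label{uv}\\
[v]_0*\bA(az^k)=z^{k-1}\varphi\,A\,(1+g_1z+\cdots)(1-\epsilon)^{-\mu-k-1/2}a.\label{va}
\end{gather}

\subsection{Vertex terms}

Let $W:=\sum_i\lan\se,v,\phi_i,\phi^i\ran_0$. Take $a=\phi_i$ and $b=\phi^i$ in \eqref{V1} and sum over $i$. By \eqref{uv} and \eqref{va},
\[ W-c\Lambda_0=-(c+r)\Lambda_0+2\str\big(Ag_1+\lambda^{-1}A(\mu+\tfrac12)\big). \]
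So $W=(1-r)\Lambda_0$ by \eqref{traces}.

On $\Mb_{1,n}$ the class $c_1(\EE)$ is $\frac1{24}$ of the push-forward of $[\Mb_{0,n+2}]$. For $n=1$ it equals $\psi_1$. For $n=2$, $\psi_1-c_1(\EE)$ is the divisor where both markings lie on a rational tail. Hence
\[ \lan zH\ran_1=\lan z^2\se,v\ran_1=\frac{\lambda\Lambda_0}{24},\qquad\lan z\se,v\ran_1=\lan H\ran_1+\frac W{24}. \]
Higher powers of $z$ give zero. Substitute \eqref{uv} into $\mathbf{Vert}$. The two contributions of $\varphi$ cancel, and
\begin{align}
\lambda\,\mathbf{Vert}&=-r\lan H\ran_1-\lambda\lan\se,v\ran_1+\frac{c\,W}{24}+\Big(\binom{c+r}2-\binom c2\Big)\frac{\Lambda_0}{24}\notag\\
&=-r\lan H\ran_1-\lambda\lan\se,v\ran_1+\frac{r^2+d-3}{48}\Lambda_0.\label{vert}
\end{align}

\subsection{Loop terms}

By \eqref{va} with $k=-1$,
\[ \mathbf{Loop}=-\frac12\str\Big(Ag_2+\frac{Ag_1(\mu-\frac12)}\lambda+\frac A{\lambda^2}\Big(\frac{\mu^2}2-\frac18-\frac r{12}\Big)\Big). \]
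The first term vanishes, and \eqref{traces} gives
\begin{equation}\label{loop}
\lambda\,\mathbf{Loop}=-\frac{\Lambda_2}4+\Big(\frac1{16}+\frac r{24}\Big)\Lambda_0 .
\end{equation}

\subsection{Proof of Theorem \ref{Main}}

Adding \eqref{vert} and \eqref{loop}, we find
\begin{equation}\label{final}
\lan H\ran_1-\frac{\Lambda_0}{24}=\partial\sF(Y,E)-\frac\lambda r\lan\se,v\ran_1 .
\end{equation}

Let $\beta$ be positive. By Lemma \ref{H1}, $\mathcal U:=R\pi_*(f^*E\ot\omega)$ is a vector bundle on $\Mb_{1,0}(Y,\beta)$. Its rank $\rho$ equals the virtual dimension. The push-forward of $[Q(\beta)]^{\vir}$ is therefore $c_\rho(\mathcal U\ot\EE^\vee)\cap[\Mb_{1,0}(Y,\beta)]^{\vir}$. The divisor equation and the relation $c_1(\EE)^2=0$ on $\Mb_{1,1}$ give
\[ \Big(\int_\beta H\Big)\deg[Q(\beta)]^{\vir}=\int_{[\Mb_{1,1}(Y,\beta)]^{\vir}}ev_1^*H\,\big(c_\rho(\mathcal U)-c_1(\EE)\,c_{\rho-1}(\mathcal U)\big). \]
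This is the $q^\beta$-coefficient of $\lan H\ran_1-\lambda^{-1}\lan zH\ran_1$, which is the left side of \eqref{final}. Take $H$ ample and apply Proposition \ref{vanish}. \qed

\begin{Rmk}
The section $s$ plays no role in \eqref{final}. Let $E$ be ample, and let $N_\beta$ be the genus one invariants of the total space of $E^\vee$. The same argument gives
\[ \sum_{\beta\ne0}(-1)^{\int_\beta c_1(Y)}N_\beta\,q^\beta=\sF(Y,E)+\frac1{24}\sum_p\log\gamma_p . \]
Formulas for split bundles over projective space are in \cite{Hu,LO}.
\end{Rmk}

\subsection{Proof of Theorem \ref{GW}}

Fix an effective class $\beta\ne0$. Then $c_1(E_\beta)=c_1(Y_\beta)$, and $E_\beta\ne0$ because $Y$ is Fano. Set $q^{\beta'}=0$ unless all the line bundles cutting out $Y_\beta$ have degree zero on $\beta'$. These line bundles are nef, so this is a homomorphism of the Novikov ring.

They are trivial on every genus zero stable map of a surviving class $\beta'$, so they do not contribute to $\cV$. By \cite{KKP}, $[\Mb_{0,2}(Y_\beta,\beta')]^{\vir}$ is the Gysin restriction of $[\Mb_{0,2}(Y,\beta')]^{\vir}$ to $ev_1^{-1}(Y_\beta)$. After the truncation, the $I$-function of $(Y,E)$ therefore restricts to that of $(Y_\beta,E_\beta)$. Theorem \ref{Wall}, applied to both pairs, shows that $\lan\;\ran^E_{1,0}$ and $\lan\;\ran^{E_\beta}_{1,0}$ have the same $q^\beta$-coefficient.

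Every class of $Y_\beta$ with image $\beta$ is positive for $E_\beta$. Indeed, a degree zero quotient of $f^*E_\beta$ would receive a nonzero map from some summand $f^*E_a$. That map would be surjective, as in Lemma \ref{H1}. This is impossible both for an ample bundle and for a line bundle of positive degree. The result now follows from Theorems \ref{Main} and \ref{Wall}. \qed

\subsection{The discriminant}

In this subsection $E$ is ample and globally generated, and $r\ge2$. Let $P$ be the bundle of lines in $E^\vee$, and let $\xi=c_1(\cO_P(1))$. Then $P$ is Fano, with $c_1(P)=r\xi$. In its small quantum product $\star$, give the weight $(-1)^{\int_\beta c_1(Y)}q^\beta Q^k$ to a class of $\xi$-degree $k$ lying over $\beta$.

At $Q=1$ the product is polynomial in $q$ and graded modulo $r$. At $q=0$ the operator $\xi\star$ is invertible. For $j\in\mathbb Z/r$, let $\Delta_j(q)$ be the superdeterminant of $\xi\star$ from degree $j-1$ to degree $j$, normalized by $\Delta_j(0)=1$. It is a polynomial if $Y$ has no odd cohomology. With $B_2(x)=x^2-x+\frac16$ and $\{x\}$ the fractional part, put
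\[ b_j:=\frac r4\,B_2\Big(\Big\{\frac{j-d/2}r\Big\}\Big)-\frac d{48r}. \]

\begin{Prop}\label{disc}
We have $\prod_{p\equiv j}\gamma_p=\Delta_j^{-1}$, and
\[ \sF(Y,E)=\sum_{j\in\mathbb Z/r}b_j\log\Delta_j-\sum_{0\le p<d/2}\Big(\frac d2-p\Big)\log(\gamma_p\gamma_{p-r}\gamma_{p-2r}\cdots). \]
\end{Prop}

\begin{proof}
Put $\bar e_\lambda:=e_\lambda(E^\vee)$. Iritani and Koto \cite[Theorem 1.1 and \S1.3]{IK} prove that the transformation
\[ a(\lambda)\longmapsto\sum_{k\ge0}Q^k\,\frac{a(\xi+kz)}{\prod_{i=1}^k\bar e_{\xi+iz}} \]
identifies the equivariant quantum $D$-module of $E^\vee$ with that of $P$, after a mirror map. It takes the shift operator to $Q$, and $\lambda$ to $z$ times the quantum connection along $Q\partial_Q$.

Their fundamental solution for $E^\vee$ is our $S(-\lambda,-z)^{-1}$. Since $E$ is ample, $R^1\pi_*(f^*E\ot\omega)=0$ for $\beta\ne0$, so this solution is the identity modulo $\bar e_\lambda$. The term $k=0$ in the transform of the $J$-function is thus $1$. The other terms are $O(z^{-r})$ by homogeneity. Hence the mirror map fixes the origin.

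At $z=0$ we obtain a graded isomorphism $\Phi:H^*(Y)[\lambda]\to H^*(P)[Q]$ over $\mathbb C[[q]]$ with
\[ \Phi\,\lambda=(\xi\star)\,\Phi,\qquad\Phi\,\bar e_\lambda\,G(-\lambda,0)=Q\,\Phi . \]
Modulo $Q$ it is the classical projection, because $\xi$ is ample. Let $\delta_p$ be the superdeterminant of $(\Phi|_{q=0})^{-1}\Phi$ in degree $p$. The second identity gives $\delta_p\prod_{i\le p-r}\gamma_i=\delta_{p-r}$. The first gives $\Delta_p=\delta_p/\delta_{p-1}$ for large $p$. This proves the first assertion.

The coefficient of $\log\gamma_p$ in \eqref{F} is $a_p=\frac d{48r}-\frac r4B_2(\frac{p-d/2}r)$. The sum $a_p+b_p$ is invariant under $p\mapsto m-p$, and it vanishes for $d/2\le p\le d/2+r$. For $p<d/2$ the relation $B_2(x+1)-B_2(x)=2x$ gives
\[ a_p+b_p=-\frac12\sum_{k\ge0}\max\Big(\frac d2-p-kr,\,0\Big). \]
The second assertion follows, since $\gamma_p=\gamma_{m-p}$.
\end{proof}

\begin{Cor}\label{BCOV}
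Suppose in addition that $d=3$, that $H^{1,j}(Y)=0$ for $j\ne1$, and that $Y$ satisfies the Virasoro constraints in genus one. Put $h=h^{1,1}(Y)$ and $t=\log q+I_1/I_0$. Then
\begin{multline*}
\lan\;\ran^\infty_{1,0}\big|_{q\mapsto e^t}-\frac1{24}\int_X\frac{I_1}{I_0}\,c_2(TX)\\
=\frac12\log\Big(I_0^{\chi_{\rm top}(X)/12-3-h}\det\Big(\frac{\partial\log q}{\partial t}\Big)\Big)+\sum_{j}b_j\log\Delta_j,
\end{multline*}
and $\sum_jb_j=-1/12$.
\end{Cor}

\begin{proof}
By \eqref{QDE}, $\II(H)=(H+z\partial)I$. Hence $\sC H=I_0\,(H+\partial(I_1/I_0))$, so $\gamma_0=I_0$ and $\gamma_1=I_0^h\det(\partial t/\partial\log q)$. Apply Theorem \ref{GW} and Proposition \ref{disc}. The last assertion follows from the multiplication formula for $B_2$.
\end{proof}

\subsection{Grassmannians and projective spaces}\label{secEx}

Let $Y=Gr(k,n)$, and let $x_1,\dots,x_k$ be the Chern roots of the dual tautological bundle. Let $E$ be a sum of Schur functors of that bundle, for partitions with $k$ positive parts, and assume $r\ge2$. Let $w$ run over the weights of $E$. For a symmetric polynomial $\phi$ put
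\begin{multline*}
U_\phi(\lambda):=\sum_{\mathbf d\in\mathbb Z_{\ge0}^k}((-1)^{k-1}q)^{|\mathbf d|}\,\phi(x+\mathbf dz)\prod_{i<j}\frac{x_i-x_j+(d_i-d_j)z}{x_i-x_j}\\
\times\frac{\prod_w\prod_{l=0}^{w(\mathbf d)-1}(\lambda+w(x)+lz)}{\prod_i\prod_{l=1}^{d_i}(x_i+lz)^n}.
\end{multline*}
Up to the signs of $q$ and $\lambda$, these are the first derivatives of the big $I$-function of $E^\vee$ \cite{BigI,Webb}. The terms with $\mathbf d\ne0$ are divisible by $e_\lambda$, so $U_1=1+O(z^{-2})$ and there is no mirror map. By the mirror theorem of \cite{BigI}, $U_\phi$ is the image under $S(\lambda,-z)^{-1}$ of a class polynomial in $z$, and this class is $1$ for $\phi=1$.

Thus $I=U_1(z)$ is the usual hypergeometric $I$-function. Let $\phi$ run over the Schur basis of $H^*(Y)$. Let $\gamma_p'$ and $\gamma_p''$ be obtained from the matrices $(U_\phi(z))$ and $(U_\phi(0))$ as $\gamma_p$ is obtained from $\II$. Then
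\[ \gamma_p=\gamma_p'/\gamma_p'', \]
which makes \eqref{F} explicit.

Take $k=1$, and let $C_i$ be the series of \cite{KL}. Then $\gamma'_p=C_0\cdots C_p$. We have $U_{x^p}(0)=x^p+O(1/z)$ for $p<r$, and $U_{x^{p+r}}(0)=x^rU_{x^p}(z)$. So $\gamma_p''=C_0\cdots C_{p-r}$. Since $C_i=1$ for $i>d+1$ \cite{Popa}, Theorem \ref{Main} becomes
\[ \lan\;\ran^{0+}_{1,0}=\sum_{i=0}^{d+1}\Big(\frac{d+1}{48}-\frac14\Big(i-\frac{d+1}2\Big)^2\Big)\log C_i . \]
For $E=\bigoplus\cO(l_a)$, Popa also shows that $C_i=C_{d+1-i}$ and $\prod_iC_i=(1-q\prod_al_a^{l_a})^{-1}$. These identities turn the display into \cite[Theorem 1.1]{KL}. Hypersurfaces are included by adding a linear equation.

\begin{Rmk}\label{sharp}
Positivity cannot be omitted from Theorem \ref{Main}, even when $Y$ is Fano and $E$ is globally generated. Take $Y=\PP^3\times\PP^3$ and $E=\cO(2,0)^{\oplus2}\oplus\cO(0,2)^{\oplus2}$. Then $X$ is an abelian surface, so $\lan\;\ran^E_{1,0}=0$ by Theorem \ref{Wall}. At $q_2=0$ the operator $\II$ acts on the first factor only, and \eqref{F} gives $\sF(Y,E)=-\log I_0=-4q_1+\cdots$.
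\end{Rmk}

\end{document}
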